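\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,a4wide}

\newcommand{\real}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\partial}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Int}{\operatorname{int}}

\newtheorem{Theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{defi}{Definition}
\newtheorem{Ex}{Example}

\begin{document}

\title[Singularities in the planar Monge problem]
{Transport rays in the planar Monge problem\\ and structure of the singularities of its solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Monge's problem with the distance cost for arbitrary continuous densities on a planar convex body. We prove that the transport density has one-sided limits at every point of every transport ray, and that it is continuous outside at most countably many rays. For positive densities the same holds for the monotone optimal map. There are no exceptional rays if the difference of the densities changes sign at most twice on each line. In this case $C^\alpha$ densities give solutions of class $C^{\alpha/(1+\alpha)}$ near every interior point where the densities differ or the transport density is positive. This exponent is optimal. Transport rays can be viewed as characteristic curves of a sub-Riemannian minimal surface.
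\end{abstract}

\maketitle

\section*{Introduction}

Let $\Omega\subset\real^2$ be a compact convex set with non-empty interior, and let $f^+,f^-\ge0$ be continuous functions on $\Omega$ with equal integrals. Put $f=f^+-f^-$. Monge's problem asks for a map that carries $f^+$ to $f^-$ with the least average displacement. The mass moves along disjoint open segments, the {\it transport rays}. Optimal maps exist (\cite{EG}, \cite{CFM}, \cite{TW}) and are not unique, but two objects are canonical (\cite{FM}). One is the {\it monotone map} $T$, which preserves the order on each ray. The other is the {\it transport density}
$$
\sigma=\int \mathcal H^1\big|_{[p,q]}\,d\pi(p,q),
$$
where $\pi$ is any optimal plan. It is a bounded function (\cite{FM}, \cite{DP}).

The continuity properties of $\sigma$ and $T$ are a long-standing open problem, see \cite{LSW1}, \cite{CI}, \cite{Dw}. In \cite{FGP} it was proved, for continuous positive densities with disjoint convex supports in the plane, that $\sigma$ is continuous and that $T$ is continuous inside the rays. Another planar continuity theorem for $T$, again under conditions on the domains and the densities, was obtained in \cite{LSW2}. In the opposite direction, $T$ need not be Lipschitz for smooth data (\cite{LSW1}), its modulus of continuity can be worse than that of the data (\cite{CI}), and $\sigma$ does not inherit their Sobolev or $BV$ regularity (\cite{Dw}). These works leave two questions open: what the discontinuities can be for general continuous densities, and which H\"older exponent, if any, holds for H\"older densities.

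Our first two theorems answer the first question in the plane.

\begin{Theorem}\label{T1}
a) At every point of every ray, $\sigma$ has an essential limit from each side of the ray that meets $\Omega$. These limits are continuous along the ray. At all other points of $\Omega$ the essential limit of $\sigma$ is $0$.\\
b) For each $\delta>0$ only finitely many rays contain a point where the two limits differ by $\delta$ or more. Thus $\sigma$ has a representative which is continuous at every point outside an at most countable family of rays, the jump rays.\\
c) If $f^\pm>0$, then $T$ also has one-sided limits along every ray, and it has a representative which is continuous outside the jump rays.
\end{Theorem}

We say that $f$ satisfies {\it condition} (S) if no line contains four points of $\Omega$ at which $f$ has, in order, the signs $+,-,+,-$. This holds, for instance, if one of the sets $\{f>0\}$, $\{f\ge0\}$, $\{f<0\}$, $\{f\le 0\}$ is convex, if $f$ is a quadratic polynomial, or if $f^\pm$ have disjoint convex supports.

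\begin{Theorem}\label{T2}
a) On every jump ray $f$ takes the signs $+,-,+,-$ in this order. In particular, under condition (S) the function $\sigma$ is continuous on $\Omega$.\\
b) If $f^\pm>0$, then the following are equivalent: $\sigma$ is continuous; $T$ is continuous; some optimal map is continuous.
\end{Theorem}

The third theorem answers the second question under condition (S), away from the boundary and from the common zeros of $f$ and $\sigma$.

\begin{Theorem}\label{T3}
Let $f\in C^{0,\alpha}(\Omega)$, $0<\alpha\le1$, satisfy condition (S). Then in $\Int\Omega$ the function $\sigma$ is locally of class $C^{0,\alpha}$ on $\{\sigma>0\}$, and locally of class $C^{0,\frac{\alpha}{1+\alpha}}$ on $\{f\ne0\}$. If $f^\pm$ are positive and of class $C^{0,\alpha}$, the same is true for $T$. The exponent $\frac\alpha{1+\alpha}$ is optimal for both $\sigma$ and $T$.
\end{Theorem}

We claim no modulus of continuity at the remaining points, and we do not treat higher dimensions. Our statements on $T$ concern densities on a common domain, so they do not formally contain those of \cite{FGP} and \cite{LSW2}.

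\vspace{5pt}

Our description of the rays parallels, and borrows terminology from, the work of Shcherbakova \cite{Sh} on minimal surfaces in $(2,3)$ sub-Riemannian manifolds. She replaces the degenerate equation of such a surface by a {\it generating curve} in the bundle of horizontal directions, which is moved by the characteristic flow. The singular set is then the zero set of one function $\phi(t,s)$, the value of the contact form on the transversal variation, and $\phi$ is computed along each characteristic. A solution of the planar Monge problem is a minimal surface of this kind. Its characteristics project to the rays, and $\sigma=\phi/J$, where $J$ is the Jacobian of the projection. Since $\phi$ vanishes at both ends of a ray, the function $J$ is determined by the position of these ends.

In \cite{Sh} the generating curve is smooth. Here it is only Lipschitz, it is defined on a Borel set, and the ends of the rays could a priori oscillate wildly. The main new step is a comparison principle, Proposition \ref{compare}, which prevents the rays lying between two long rays from breaking. Its proof doubles the transversal variable, a device due to Kruzhkov (see \cite{AC}). The passage from a planar flow to a height function is familiar from the least gradient problem (\cite{GRS}). For the Heisenberg group, the equation satisfied by $\sigma$ along characteristics appears in \cite{CHMY}.

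\section{Transport rays as characteristic curves}

\subsection{Rays and associated objects}

We use two standard facts (\cite{CFM}, \cite[Chapter 3]{San}). First, optimal plans exist, and there is a $1$-Lipschitz function $u$ on $\Omega$ such that a plan is optimal if and only if it is concentrated on the pairs with $u(q)-u(p)=|q-p|$. For such a pair with $p\ne q$ we call $[p,q]$ a {\it $u$-segment}. A {\it ray} is the relative interior of a maximal $u$-segment. Second, the endpoints of the rays form a Lebesgue null set.

Let $\cT$ be the union of the rays. For $p\in\cT$ we denote by $e(p)=(e_1,e_2)$ the direction of its ray, and by $\lambda(p)$ the distance from $p$ to the nearer end. Off $\cT$ we set $\lambda=0$. A non-degenerate limit of $u$-segments is a $u$-segment, so $\lambda$ is upper semicontinuous. We put $N=\max|f|$ and assume $N>0$. Discs $B(p,\rho)$ are closed, and $c,C$ denote positive constants.

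\begin{proposition}\label{slope}
Let $\lambda(p)\ge r>0$, and let $q$ be an end of a $u$-segment of length $r$ and direction $e'$. Then $|e'-e(p)|\le3|p-q|/r$.
\end{proposition}
\noindent{\bf Proof.} Changing the sign of $u$ if necessary, we assume that $q$ is the initial point. Put $e=e(p)$, $w=q-p$ and $\theta=|e-e'|$. Comparing the values of $u$ at $q$ and $p+re$, and at $q+re'$ and $p-re$, we get
$$
3r\le|re-w|+|w+r(e+e')|.
$$
Apply $|X|\le(|X|^2+l^2)/(2l)$ to the two terms, with $l=r$ and $l=2r$. This gives $(r\theta)^2\le2r\theta|w|+3|w|^2$, that is, $r\theta\le3|w|$. $\square$

\vspace{5pt}

In particular, a point of a ray lies in the closure of no other ray, and $e$ is Lipschitz on each set $\{\lambda\ge r\}$.

\subsection{Generating curves}

The next statement is essentially known (\cite{EG}, \cite{CFM}, \cite{FM}). We prove it in the form that we need.

\begin{proposition}\label{gen}
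There is a set $G\subset\Omega$ of full measure, made of whole rays and of points lying in the closure of no ray, with the following properties.\\
a) On $G\setminus\cT$ we have $f=0$. Each ray in $G$, parametrized by arc length $t\in(a,b)$, carries a positive affine function $J$, its weight, such that
\begin{equation}\label{phi}
\phi(t):=\int_a^t fJ\ge0,\qquad \phi(b)=0.
\end{equation}
b) The transport density of every optimal plan is the function equal to $\phi/J$ on these rays and to $0$ on $G\setminus\cT$. On almost every ray the plan carries $f^+J\,dt$ to $f^-J\,dt$.\\
c) If $\sigma\ge c$ almost everywhere in an open set, then $\sigma\ge c$ at all points of $G$ in this set.
\end{proposition}
\noindent{\bf Proof.} Let $\gamma(s)$ be a horizontal or vertical line with a rational offset. Restrict $s$ to the compact set where $\lambda(\gamma(s))\ge1/n$ and $e(s)=e(\gamma(s))$ makes an angle at least $\pi/4$ with the line. Then $s\mapsto(\gamma(s),e(s))$ is a Lipschitz generating curve, and countably many such curves generate all rays. Passing to Borel sets of parameters, we count each ray once. The map
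$$
(t,s)\mapsto\gamma(s)+te(s),\qquad a(s)<t<b(s),
$$
is injective and Lipschitz. Its Jacobian $J=\det(e,\gamma'+te')$ is affine in $t$, and $J(0,s)\neq0$.

Apart from countably many values of $s$, there are $s_i\to s$, $s_i\ne s$, with $a(s_i)\to a(s)$ and $b(s_i)\to b(s)$. Since rays are disjoint, $\det(e(s),\gamma(s_i)+te(s_i)-\gamma(s))$ has no zero on a given compact part of $(a(s),b(s))$ for large $i$. Dividing by $s_i-s$, we see that for almost every $s$ the function $J(\cdot,s)$ does not change sign. So we may take it positive, and the Lebesgue measure on $\cT$ is $J\,dt\,ds$.

An optimal plan has absolutely continuous marginals. Hence it is concentrated on the diagonal and on ordered pairs of points of one ray. It follows that $f=0$ almost everywhere off $\cT$. Disintegrating the plan with respect to $s$, we get plans from $f^+J\,dt$ to $f^-J\,dt$ that move the mass forward. The mass passing through $t$ equals $\phi(t)$. This proves a) and b).

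For c) it is enough to consider rational discs and rational $c$. As $\sigma$ is continuous along each ray of $G$, a ray which violates c) meets a fixed null set in positive length. Such rays fill a null set. We discard them, together with the exceptional points off $\cT$. $\square$

\vspace{5pt}

We call the points and the rays of $G$ {\it good}. If $t-a\le b-t$, then $J\le2J(t)$ on $(a,t)$, and similarly at the other end. Therefore
\begin{equation}\label{bound}
\sigma\le2N\lambda\quad\text{on }G.
\end{equation}
A good ray cannot end while $\phi$ is strictly increasing, and $\int_0^tJ\ge tJ(t)/2$. Thus for good $p$
\begin{equation}\label{forward}
f\ge c>0\text{ on }B(p,\rho)\cap\Omega\quad\Longrightarrow\quad p+te(p)\text{ lies on the ray of $p$ and }\sigma(p+te(p))\ge ct/2
\end{equation}
for $0\le t\le\rho$. Where $f<0$ the same holds in the backward direction.

\begin{defi}
An arch is an oriented open segment $I=(a,b)$ in $\Omega$ with a positive affine weight $J$, such that $\phi(t)=\int_a^tfJ$ is positive on $I$ and $\phi(b)=0$. The function $S_I=\phi/J$ is the profile of the arch.
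\end{defi}

As in (\ref{bound}), $S_I\le 2N\operatorname{dist}(\cdot,\dd I)$. Each point of an arch is preceded by a point where $f>0$ and followed by a point where $f<0$. For an affine function $L$ the expression $L'J-LJ'$ is constant, and integration by parts gives
\begin{equation}\label{unique}
\int_IfL=-(L'J-LJ')\int_I\frac{\phi}{J^2}.
\end{equation}
So the multiples of $J$ are the only affine functions with $\int_IfL=0$. In particular, the segment $I$ determines the profile.

\subsection{The minimal surface and its flux}

Fix Cartesian coordinates $(x,y)$, extend $f$ continuously to the plane, and put $F(x,y)=\int_0^xf(\xi,y)\,d\xi$. Integrating by parts along the good rays, we find $\operatorname{div}(\sigma e)=f$ in $\Int\Omega$. Hence there is a Lipschitz function $z$ on $\Omega$ with
\begin{equation}\label{height}
dz+F\,dy=\sigma\,(e_1\,dy-e_2\,dx)\quad\text{almost everywhere.}
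\end{equation}

\noindent{\bf Remark.} The kernel of $\omega=dz+F\,dy$ is spanned by $X_1=\dd_x$ and $X_2=\dd_y-F\dd_z$. This is a $(2,3)$ structure, which is contact where $f\ne0$. The graph of $z$ has the horizontal area element $\sigma\,dx\,dy$ and is calibrated by $du\wedge\omega$. On this graph $\omega(\dd_s)=\pm\sigma J=\pm\phi$. Up to the normalization of $\omega$, this is the function $\phi$ of \cite[Section 2.3]{Sh}.

\vspace{5pt}

The {\it flux} through a vertical segment in $\Omega$ is
$$
M(x;y_1,y_2)=z(x,y_2)-z(x,y_1)+\int_{y_1}^{y_2}F(x,y)\,dy.
$$
It is continuous, it is additive with respect to the segment, and it equals $\int_{y_1}^{y_2}\sigma e_1\,dy$ for almost every $x$.

\begin{proposition}\label{flux}
Suppose that the graphs of affine functions $y_1\le y_2$ over an interval lie in rays, good or not. Then on this interval
$$
\frac d{dx}M(x;y_1(x),y_2(x))=\int_{y_1(x)}^{y_2(x)}f(x,y)\,dy.
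$$
\end{proposition}
\noindent{\bf Proof.} Let $p$ vary in a compact piece of a ray. By (\ref{bound}) and Proposition \ref{slope} with $r=\min\{\lambda(p),\lambda(q)\}$, we have $\sigma(q)|e(q)-e(p)|\le C|q-p|$ for good $q\in\cT$. By (\ref{height}), the integral of $dz+F\,dy$ over almost every parallel copy of the piece in $\Omega$, at distance $\eps$, is $O(\eps)$. So the integral over the piece itself vanishes. Thus $\frac d{dx}z(x,y_i(x))=-Fy_i'$, and it remains to differentiate the definition of $M$. $\square$

\section{Structure of the singularities}

\subsection{The comparison principle}

\begin{proposition}\label{compare}
Let $R$ be a ray on the $x$-axis with direction $(1,0)$, and let $I=(a,b)\subset R$ be an arch with the same direction. Let $R_n$ be rays such that, over each compact part of $I$ and for large $n$, $R_n$ is the graph of an affine function $Y_n>0$, and $Y_n\to0$. Then for every $x_*\in I$
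$$
\liminf\sigma(q)\ge S_I(x_*)\quad\text{as }q\to(x_*,0),\quad q\in G\cap\{y>0\}.
$$
\end{proposition}
\noindent{\bf Proof.} {\it Step 1: a barrier.} Write $f_0(x)=f(x,0)$, and let $J,\phi$ belong to $I$. By Sard's theorem the $C^1$ function $\phi$ has arbitrarily small regular values $\eta>0$. Let $(a_1,b_0)$ be the component of $\{\phi>\eta\}$ containing $x_*$. Then $f_0(a_1)>0>f_0(b_0)$. For small $\theta>0$ and $b_1$ near $b_0$ put
$$
K(x)=J(x)^{1-2\theta}(x-a_1)^\theta(b_1-x)^\theta,\qquad S(x)=\frac1{K(x)}\int_{a_1}^xf_0K.
$$
As $\theta\to0$, the integral $\int_{a_1}^{b_1}f_0K$ tends to $\phi(b_1)-\eta$, which changes sign at $b_0$. We can therefore choose $b_1=b_1(\theta)\to b_0$ so that this integral vanishes.

For small $\theta$ the function $S$ is positive on $(a_1,b_1)$. Near the ends this follows from the sign of $f_0$, and elsewhere from the uniform convergence of $KS$ to $\phi-\eta$. Moreover, $S(x_*)$ is as close to $S_I(x_*)$ as we wish. We fix $\eta$ and $\theta$, and put $D(x)=\min\{x-a_1,b_1-x\}$. Then $S$ is continuous, it vanishes at $a_1$ and $b_1$, and
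\begin{equation}\label{barrier}
S\ge cD,\qquad (SK)'=f_0K,\qquad K''\le-\theta^2K/D^2.
\end{equation}
The last inequality holds because a product $K=\prod L_i^{\theta_i}$ of positive affine functions with $\sum\theta_i=1$ satisfies
$$
K''/K=-\sum_{i<j}\theta_i\theta_j\,(L_i'/L_i-L_j'/L_j)^2.
$$

Let $Q_n=\{a_1\le x\le b_1,\ 0\le y\le Y_n(x)\}\subset\Omega$. We will show that for large $n$
\begin{equation}\label{Psi}
\Psi(x,y_1,y_2):=M(x;y_1,y_2)-S(x)(y_2-y_1)\ge0
\end{equation}
whenever $(x,y_i)\in Q_n$ and $y_1\le y_2$. Then $\sigma\ge S$ almost everywhere in $Q_n$, and Proposition \ref{gen}\,c) completes the proof. The constants below do not depend on $n$.

\vspace{3pt}
{\it Step 2: the rays through a minimum point.} Choose $\rho>0$ so that $f$ does not vanish in $\Omega$ within distance $3\rho$ of $(a_1,0)$ and $(b_1,0)$. Let $q=(x,y)\in Q_n$ be good, with $n$ large. If $D(x)\le\rho$, then by (\ref{forward}) the point $q$ is an end of a $u$-segment of length $\rho$. If $D(x)\ge\rho$ and $\sigma(q)\ge S(x)/3$, then $\lambda(q)\ge c$ by (\ref{bound}). In both cases Proposition \ref{slope}, applied with $p=(x,0)$, gives $e_1(q)\ge1/2$ for large $n$. In particular, $M\ge0$ where $D\le\rho$, so (\ref{Psi}) holds for $x=a_1$ and $x=b_1$.

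Suppose that $\Psi$ has a negative minimum, attained at $(x_0,y_1,y_2)$. Then $a_1<x_0<b_1$ and $y_1<y_2$. We claim that each point $p_i=(x_0,y_i)$ lies on a ray which is a graph over $[x_0-2h,x_0+2h]$. Here $h=c_1D(x_0)$ with a constant $c_1\le1/4$.

This is clear if $p_i$ lies on $R$ or $R_n$. Otherwise $p_i$ is interior to $Q_n$. If we had $\sigma\le S(x_0)/2$ almost everywhere near $p_i$, then
$$
M(x_0;y',y'')\le \tfrac12S(x_0)(y''-y')
$$
for all $y'<y''$ near $y_i$, by continuity of $M$. Enlarging $[y_1,y_2]$ at the end $y_i$ would then decrease $\Psi$. So $p_i$ is a limit of good points with $\sigma\ge S(x_0)/2$. Hence $\lambda(p_i)\ge S(x_0)/(4N)$ and $e_1(p_i)\ge1/2$. The claim now follows from $S\ge cD$.

\vspace{3pt}
{\it Step 3: motion along the characteristics.} Let $y_1(x)$ and $y_2(x)$ describe these two rays. Distinct rays are disjoint, so $0\le y_1(x)<y_2(x)\le Y_n(x)$ for $|x-x_0|\le2h$. The function $\ell=y_2-y_1$ is thus affine and positive there. On $[x_0-h,x_0+h]$ the functions $\ell$, $K$, $D$ are comparable to their values at $x_0$, uniformly in $x_0$.

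Put $\psi(x)=\Psi(x,y_1(x),y_2(x))$, $W=K'\ell-K\ell'$ and $\eps_n=\max_{Q_n}|f-f_0|$. Proposition \ref{flux} and (\ref{barrier}) give
$$
\Big|\psi'-\frac SKW\Big|\le\eps_n\ell,\qquad W'=K''\ell\le-\theta^2\frac{K\ell}{D^2}.
$$
If $W(x_0)\le0$, then $SW/K\le-c\,\ell(x_0)(x-x_0)/D(x_0)$ on $[x_0,x_0+h]$. Hence
$$
\psi(x_0+h)-\psi(x_0)\le h\,\ell(x_0)\,(2\eps_n-c_2),\qquad c_2>0.
$$
If $W(x_0)\ge0$, the same bound holds for $\psi(x_0-h)-\psi(x_0)$. Since $\eps_n\to0$, this contradicts minimality for large $n$. $\square$

\subsection{One-sided limits and jump rays}

We first describe the limits of good rays. Let $p_n\to p$ be good points with $\sigma(p_n)\to m>0$. By (\ref{bound}), $p$ lies on a ray $R$, and $e(p_n)\to e(p)$. Write the weight of the ray $R_n$ of $p_n$ as $1+k_nt$, where $t=0$ at $p_n$. Then $|k_n|\le1/\lambda(p_n)$ is bounded.

Along a subsequence the numbers $k_n$ converge, and the rays $R_n$ converge to a segment in the closure of $R$. The relations (\ref{phi}) pass to the limit. The component of $\{\phi>0\}$ containing $p$ is then an arch $I\subset R$, which we call a {\it limit arch}. We have $S_I(p)=m$ and
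\begin{equation}\label{limarch}
\sigma(p_n+te(p_n))\to S_I(p+te(p))\quad\text{whenever }p+te(p)\in I.
\end{equation}

\vspace{5pt}
\noindent{\bf Proof of Theorem \ref{T1}.} a) If $p\notin\cT$, then $\sigma\to0$ at $p$ by (\ref{bound}) and the semicontinuity of $\lambda$.

Let $p$ lie on a ray $R$, and fix a side of $R$ that meets $\Omega$. By convexity, $\Omega$ contains a half-disc centred at $p$ on this side. Let $m$ be the upper limit of $\sigma$ at $p$ along the good points of this side. If $m=0$, the limit exists. If $m>0$, take a sequence realizing $m$ and a limit arch $I$. The rays $R_n$ do not meet $R$, so over compact parts of $I$ they stay on the chosen side. By Proposition \ref{compare}, the lower limit of $\sigma$ is at least $S_I(p)=m$. So the limit exists again.

We denote the limits from the two sides by $\sigma^\pm$ and call them the {\it traces}. Since they exist at every point of $R$, they are continuous on $R$. Also $\sigma^\pm\le2N\lambda$. By (\ref{limarch}), a trace equals $S_I$ on each limit arch $I$ obtained from its side. As $S_I$ tends to $0$ at the ends of $I$, we conclude:
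\begin{equation}\label{trace}
\text{each component of $\{\sigma^\pm>0\}$ is an arch, and $\sigma^\pm$ is its profile.}
\end{equation}

b) Suppose that $|\sigma^+-\sigma^-|\ge\delta$ at points $p_n$ of pairwise distinct rays. Then $\lambda(p_n)\ge\delta/(2N)$. A subsequence converges to a point $p$ of a ray $R$ and lies strictly on one side of $R$. Arbitrarily near each $p_n$ there are good points where the values of $\sigma$ differ by at least $\delta/2$. This contradicts the existence of the trace at $p$.

So the traces differ on at most countably many rays. At every point outside these rays $\sigma$ has an essential limit, and these limits define the required representative. After discarding a null part of $G$, it agrees with $\sigma$ on $G$.

c) The monotone map is the identity on $G\setminus\cT$. On a good ray it is the increasing map from $f^+J\,dt$ to $f^-J\,dt$. If $J=1+kt$ is normalized at $p$, this means that
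\begin{equation}\label{map}
T(p)=p+\tau e(p),\qquad \int_0^\tau f^-(p+te(p))\,(1+kt)\,dt=\sigma(p),\qquad \tau\ge0,\quad 1+k\tau\ge0.
\end{equation}
These conditions determine $\tau$, and they give $\tau\le2\sigma(p)/\min f^-$. So $T(p_n)\to p$ whenever $p_n\to p$ and $\sigma(p_n)\to0$.

Now let $p_n\to p$ from a side where the trace at $p$ is positive. Every limit arch is the component in (\ref{trace}) that contains $p$. Hence $k_n$ converges to the coefficient $k$ of this arch, and $T(p_n)$ converges to the solution of (\ref{map}). Thus $T$ has one-sided limits, and they are determined by the functions $\sigma^\pm$. They coincide unless $R$ is a jump ray. $\square$

\vspace{5pt}
\noindent{\bf Proof of Theorem \ref{T2}.} a) Let $R$ be a ray both of whose sides meet $\Omega$, and let $p\in R$ with $f(p)>0$. Apply (\ref{forward}) to good points tending to $p$ from either side. By Proposition \ref{slope} their directions tend to $e(p)$. Hence $\sigma^\pm(p+te(p))>0$ for small $t>0$. The case $f(p)<0$ is symmetric. So $f$ vanishes on $R$ outside the closure of $\{\sigma^+>0\}$, and also outside the closure of $\{\sigma^->0\}$.

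Suppose that the pattern $+,-,+,-$ does not occur on $R$. By (\ref{trace}) each trace has at most one arch. If $f\equiv0$ on $R$, both traces vanish. Otherwise they have arches $I^\pm$ with weights $J^\pm$, these arches overlap, and
$$
\int_{I^+}fJ^-=\int_RfJ^-=\int_{I^-}fJ^-=0.
$$
By (\ref{unique}) we may take $J^+=J^-$. Both arches are then the positivity set of the same primitive of $fJ^+$. Thus $\sigma^+=\sigma^-$.

b) The function $\sigma$ is continuous exactly when there are no jump rays, and then $T$ is continuous by Theorem \ref{T1}. It remains to exclude jump rays when there is a continuous optimal map $T_0$. As $f^+>0$, we have $u(T_0q)-u(q)=|T_0q-q|$ for all $q$. Discarding a null part of $G$, we may assume that on every good ray
\begin{equation}\label{cross}
\sigma(t)J(t)=\int_{\{t':\ t'<t<T_0(t')\}}f^+J\,dt'.
\end{equation}
Let $p\in R$. We claim that $\sigma^+(p)>0$ if and only if $p$ lies in an open segment $(q,T_0q)$.

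Let $\sigma^+(p)>0$, and let $p_n\to p$ be good points on the corresponding side. Normalize $J$ at $p_n$. For small $\eta$, the mass in (\ref{cross}) that starts or arrives within distance $\eta$ of $p_n$ is at most $C\eta$. So for a fixed small $\eta$ there are segments $[q_n,T_0q_n]$ containing $p_n$ at distance at least $\eta$ from both ends. We pass to the limit, using the continuity of $T_0$.

Conversely, let $p\in(q,T_0q)$. This segment lies in $R$. Moving $q$ slightly forward, we may assume that $q\in R$. Put $l=|p-q|$ and take good points $q_n\to q$ on the chosen side. Since $T_0q_n\to T_0q$, the points $p_n=q_n+l\,e(q_n)$ lie on the rays of $q_n$ and tend to $p$ from the same side. For a fixed small $\eta$ and large $n$, the map $T_0$ sends all points $q_n+te(q_n)$, $0<t<\eta$, beyond $p_n$. Since $J(t)\ge tJ(l)/l$, formula (\ref{cross}) gives $\sigma(p_n)\ge\eta^2\min f^+/(2l)$. This proves the claim.

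The criterion in the claim does not involve the side. So the two traces have the same arches, and by (\ref{unique}) and (\ref{trace}) they coincide. $\square$

\subsection{H\"older regularity of the generating curve}

In this subsection and the next, $f\in C^{0,\alpha}(\Omega)$ satisfies (S). So $\sigma$ is continuous, and by an arch we now mean a component of $\{\sigma>0\}$ in a ray. For $\sigma(p)>0$ we write the weight of the arch through $p$ as $1+k(p)t$. Then $|k(p)|\le2N/\sigma(p)$.

By continuity, (\ref{forward}) extends to all points in the following form. If $f\ge c>0$ on $B(q,\rho)\subset\Omega$, then $q$ is a point or the initial point of an arch, with some direction $e$, and $\sigma(q+te)\ge ct/2$ for $0\le t\le\rho$.

Take a point of $\Int\Omega$ where $\sigma>0$ as the origin, with $e=(1,0)$ there. Its arch contains points $x_1<0<x_2$ with $f(x_1,0)>0>f(x_2,0)$. Fix a thin rectangle $\Pi=[x_1,x_2]\times[-r_1,r_1]\subset\Int\Omega$ such that $\sigma>0$ on $\Pi$, $f>0$ on its left side, and $f<0$ on its right side.

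For $|y|\le r_0$, where $r_0\le1$ is small, the arch $I_y$ through $(0,y)$ is the graph of
$$
Y(x,y)=y+v(y)x,\qquad a(y)<x<b(y),
$$
and it crosses the middle halves of both vertical sides of $\Pi$. We call this family of arches a {\it chart}. Write the weight of $I_y$ as $j(x,y)=1+\kappa(y)x$. Let $f_y(x)$ and $g(x,y)$ be the values of $f$ and $\sigma e_1$ at $(x,Y(x,y))$. Then
\begin{equation}\label{ode}
g(x,y)\,j(x,y)=\int_{a(y)}^xf_y\,j\,d\xi=-\int_x^{b(y)}f_y\,j\,d\xi.
\end{equation}
In particular, $\kappa(y)$ solves the linear equation
$$
g(x,y)(1+\kappa x)-g(0,y)=\int_0^xf_y(\xi)(1+\kappa\xi)\,d\xi.
$$
For a fixed small $x>0$ the coefficient of $\kappa$ is non-zero, so $\kappa$ is continuous. The function $v$ is Lipschitz, and by Proposition \ref{flux} every limit of its difference quotients at $y$ solves the same equation. Therefore $v\in C^1$, $v'=\kappa$, and $\dd_yY=j$.

Condition (S) has two further consequences.
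\begin{itemize}
\item[(i)] $f_y\ge0$ on $(a(y),x_1)$. Indeed, a negative value there would be preceded by a positive one, and followed by the signs $+,-$ at $x_1,x_2$.
\item[(ii)] Let an arch directed to the right contain, or start at, a point $q$ to the left of $\Pi$ with $f(q)>0$. If its line crosses both vertical sides of $\Pi$, then the arch itself crosses $\Pi$. Indeed, (S) gives $f\ge0$ between $q$ and $\Pi$, so the arch cannot end there. It cannot end in $\Pi$ either.
\end{itemize}

The next proposition says that the initial point of $I_y$ can move quickly only where $f$ is small or where the Jacobian $j$ almost vanishes. The constants depend only on $\Omega$, $f$ and the chart.

\begin{proposition}\label{ends}
Let $U=[y_0-\delta,y_0+\delta]\subset[-r_0,r_0]$ and $0<d\le\delta/4$. Let $\eta$ be the oscillation of $\kappa$ on $U$, and let $\mu$ be its largest oscillation on subintervals of $U$ of length $d$. Let $y,y'\in[y_0-d,y_0+d]$ with $|y-y'|\le d$. There are constants $\Lambda$, $C$ such that, if
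$$
a(y)<x<a(y'),\qquad t:=x-a(y)\ge\Lambda d/\delta,\qquad f_y(x)\ge\Lambda d^\alpha,
$$
then $t\le C\mu$ and $j(x,y)\le C\eta$.
\end{proposition}
\noindent{\bf Proof.} Put $p=(x,Y(x,y))$, $q=(x,Y(x,y'))$ and $h=|p-q|\le Cd$. We have $\lambda(p)\ge ct$. Also $B(p,ct)\subset\Omega$, because the convex set $\Omega$ contains the initial point of $I_y$ and a disc of fixed radius around $(0,y)$. Hence $f>0$ on a disc $B(q,\Lambda'd)\subset\Omega$ with $\Lambda'd\le\lambda(p)$, where $\Lambda'$ is as large as we wish if $\Lambda$ is large.

So $q$ is a point or the initial point of an arch which continues for the length $\Lambda'd$. By Proposition \ref{slope} its direction differs from $e(p)$ by at most $C/\Lambda'$. Since also $h\le C/\Lambda$, property (ii) applies for large $\Lambda$, and this arch crosses $\Pi$. Its length after $q$ is thus at least $ct$. A second use of Proposition \ref{slope} shows that it meets the $y$-axis at a point $y''$ with
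$$
|y''-y|\le Ch/t\le C\delta/\Lambda\le\delta/2.
$$

We have $y''\ne y'$, because $a(y'')\le x<a(y')$. As $Y(x,y'')=Y(x,y')$, Rolle's theorem gives a point $\bar y\in U$ between $y'$ and $y''$ with $j(x,\bar y)=0$. Write $j$ for $j(x,y)$. Then $j=(\kappa(y)-\kappa(\bar y))x\le C\eta$.

Dividing the interval between $y$ and $\bar y$ into steps of length $d$, and using $\dd_yY=j$, we also get
$$
j\le C\Big(1+\frac h{td}\Big)\mu,\qquad h\le d\,(j+C\mu).
$$
Thus $tj\le C(t+j+\mu)\mu$. The weight is non-negative at $a(y)$ and equals $1$ at $0$, so $t\le Cj$. If $j\le\mu$, this already gives $t\le C\mu$. If $j\ge\mu$, then $tj\le Cj\mu$, and the conclusion is the same. $\square$

\begin{proposition}\label{holder}
The functions $\kappa$ and $g(0,\cdot)$ are of class $C^{0,\alpha}$ near $y=0$. Consequently, $\sigma$ and $k$ are locally of class $C^{0,\alpha}$ on $\{\sigma>0\}\cap\Int\Omega$.
\end{proposition}
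\noindent{\bf Proof.} We keep the notation of Proposition \ref{ends} and put $E=d/\delta+d^\alpha+\eta\mu$. Let $a(y)\le a(y')$. By (i) and Proposition \ref{ends},
$$
0\le\int_{a(y)}^{a(y')}f_y(x)\,j(x,y)\,dx\le CE.
$$
Put $\Delta g=g(0,y)-g(0,y')$ and $\Delta\kappa=\kappa(y)-\kappa(y')$. Since $|f_y-f_{y'}|\le Cd^\alpha$ on $(a(y'),0)$, the first equality in (\ref{ode}) gives
$$
|\Delta g+A\,\Delta\kappa|\le CE,\qquad A=-\int_{a(y')}^0xf_{y'}(x)\,dx=\int_{a(y')}^0\frac{g(x,y')}{j(x,y')}\,dx\in[c,C].
$$
If $a(y)>a(y')$, we exchange $y$ and $y'$ and get an inequality of the same form. The terminal points are treated by changing the signs of $x$, $f$ and $u$. This preserves (S) and changes the sign of $\kappa$, so it gives $|\Delta g-B\,\Delta\kappa|\le CE$ with $B\in[c,C]$. Therefore
\begin{equation}\label{absorb}
|\Delta\kappa|+|\Delta g|\le C_0\,(d/\delta+d^\alpha+\eta\mu).
\end{equation}

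Choose $r\le r_0$ so that the oscillation of $\kappa$ on $[-r,r]$ is at most $1/(4C_0)$. For $d\le1$ consider the finite quantity
$$
P(d)=\sup\big\{(r-|y|)\,|\kappa(y)-\kappa(y')|:\ |y|,|y'|\le r,\ |y-y'|\le d\big\}.
$$
Given such $y,y'$, take $y_0=y$ and $\delta=(r-|y|)/2$. If $d>\delta/4$, then $2\delta|\Delta\kappa|\le Cd$. Otherwise $\mu\le P(d)/\delta$, and (\ref{absorb}) gives $2\delta|\Delta\kappa|\le Cd^\alpha+P(d)/2$. Hence $P(d)\le Cd^\alpha$. So $\kappa\in C^{0,\alpha}[-r/2,r/2]$, and by (\ref{absorb}) the same holds for $g(0,\cdot)$.

Finally, $(x,y)\mapsto(x,Y(x,y))$ is a $C^1$ diffeomorphism near the origin. The assertion on $\sigma$ follows from (\ref{ode}), and the assertion on $k$ follows from $k=e_1\kappa/j$. $\square$

\vspace{5pt}

Now apply Proposition \ref{ends} with $\delta=r/4$ and $\mu\le Cd^\alpha$. For a given $c_0>0$ and all sufficiently close $y,y'\in[-r/2,r/2]$ with $a(y)<a(y')$, we obtain
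\begin{equation}\label{start}
f_y\ge c_0\text{ on }(a(y),a(y'))\quad\Longrightarrow\quad a(y')-a(y)\le C|y-y'|^\alpha.
\end{equation}

\subsection{Local structure near the ends of the rays}

\noindent{\bf Proof of Theorem \ref{T3}.} Let $p_0\in\Int\Omega$ and let $p,p'$ be near $p_0$. Put $d=|p-p'|$ and $m=\sigma(p)\ge\sigma(p')$.

\vspace{5pt}
\noindent{\bf Case 1: $\sigma(p_0)>0$.} By Propositions \ref{slope} and \ref{holder},
\begin{equation}\label{est}
m\,|e(p)-e(p')|\le Cd,\qquad |\sigma(p)-\sigma(p')|+m^2|k(p)-k(p')|\le C(d/m)^\alpha.
\end{equation}
Here $m$ is bounded from below, so the right-hand side is at most $Cd^\alpha$.

\vspace{5pt}
\noindent{\bf Case 2: $\sigma(p_0)=0$ and $f(p_0)\ne0$.} Let $\Lambda$ be a large constant. If $m\le\Lambda d^{\alpha/(1+\alpha)}$, the required bounds for $\sigma$ and $T$ are immediate, since $|T-\mathrm{id}|\le C\sigma$. Otherwise $H=d/m$ satisfies
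$$
H^\alpha\le\Lambda^{-\alpha}d^{\frac\alpha{1+\alpha}}\le\Lambda^{-1-\alpha}m.
$$
We will show that (\ref{est}) holds in this situation too.

By symmetry we assume that $f\ge c_0>0$ on $B(p_0,3\rho)\subset\Int\Omega$. We take $p,p'\in B(p_0,\rho)$ so close to $p_0$ that $m<c_0\rho/2$. Consider arches that contain or start at $p$ and $p'$. Let $e,e'$ be their directions, and let $p-t_0e$ and $p'-t_0'e'$ be their initial points. Since $\sigma(p)\ge c_0\min\{t_0,\rho\}/2$, we have $t_0<\rho$ and $cm\le t_0\le Cm$. Likewise $t_0'<\rho$.

Proposition \ref{slope} gives $|e-e'|\le CH$. The points $q=p+\rho e$ and $q'=p'+\rho e'$ are therefore at distance at most $CH$. They belong to the compact set $\{\sigma\ge c_0\rho/2\}\cap B(p_0,2\rho)$, which we cover by small neighborhoods of the origins of finitely many charts. If $\Lambda$ is large, both arches belong to one chart, with $|y-y'|\le CH$. Proposition \ref{holder} and (\ref{start}) give
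$$
|k(q)-k(q')|\le CH^\alpha,\qquad |t_0-t_0'|\le CH^\alpha.
$$
For large $\Lambda$ it follows that $t_0'$ is also comparable to $m$.

The weight is non-negative at the initial point, so $1-\rho k(q)\ge t_0/(t_0+\rho)\ge cm$. The same holds for $q'$. Since $k(p)=k(q)/(1-\rho k(q))$, we get
$$
|k(p)-k(p')|=\frac{|k(q)-k(q')|}{(1-\rho k(q))(1-\rho k(q'))}\le\frac{CH^\alpha}{m^2}.
$$
Now compare the formula
$$
\sigma(p)=\int_{-t_0}^0f(p+te)\,(1+k(p)t)\,dt
$$
with the same formula at $p'$. The integrands are bounded, and corresponding points are at distance at most $Cd$. Hence $|\sigma(p)-\sigma(p')|\le CH^\alpha$. This proves (\ref{est}), and with it the assertion on $\sigma$.

\vspace{5pt}
\noindent{\bf The monotone map.} It remains to deduce $|T(p)-T(p')|\le C(d/m)^\alpha$ from (\ref{est}). By the proof of Theorem \ref{T1}, formula (\ref{map}) holds wherever $\sigma>0$. In it $\tau\le C\sigma$ and $|k|\tau\le C$.

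We claim that $J=1+kt\ge c$ on $[0,\tau]$. Only $k<0$ needs an argument. By (\ref{map}), $\phi(t)\ge\int_0^tf^+J$ for $0\le t\le\tau$. So $T(p)$ lies in the arch, and $\phi(\tau)\ge c\tau$. Integrating from the terminal point, we also have $\phi(\tau)\le NJ(\tau)^2/(2|k|)$. Thus $J(\tau)^2\ge c|k|\tau=c(1-J(\tau))$, which proves the claim.

We now subtract the equations (\ref{map}) for $p$ and $p'$. By the claim,
$$
c\,|\tau-\tau'|\le|\sigma(p)-\sigma(p')|+C\big(d+m|e(p)-e(p')|\big)^\alpha+Cm^2|k(p)-k(p')|.
$$
Since $|T(p)-T(p')|\le d+|\tau-\tau'|+Cm|e(p)-e(p')|$, the estimate follows from (\ref{est}). The optimality of the exponent is shown in Example \ref{ex1}. $\square$

\subsection{Examples}

In both examples we give a $1$-Lipschitz function $u$ and a family of $u$-segments which carries $f$ and whose Jacobians satisfy (\ref{phi}). We take a large constant for $f^-$ and put $f^+=f^-+f$. The monotone transport along these segments is then optimal, and $\sigma=\phi/J$.

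\begin{Ex}\label{ex1}{\rm (The exponents are optimal.) We use the family of segments from \cite{LSW1} and \cite{CI}, with a density chosen to satisfy (S). Let $\gamma=1/\alpha$ and $\Omega=\{|y|\le x+1,\ x\le2\}$. Consider the segments
$$
y=\pm s^\gamma(x+s),\qquad -s\le x\le2,\quad 0\le s\le1,
$$
directed to the right. In the open upper half of $\Omega$ their directions form a smooth unit field with straight integral curves. Such a field has zero curl, so it is the gradient of a function $u$. We extend $u$ evenly in $y$.

Up to a factor depending on $s$, the Jacobian is $j=\gamma(x+s)+s$. Put $f=1-x$ for $x\le1$, and $f=\nu(s)(1-x)$ for $x\ge1$. The smooth positive function $\nu$ is defined by $\int_{-s}^2fj\,dx=0$. On $\{x\ge1\}$ the parameter $s$ is a $C^{0,\alpha}$ function of $(x,y)$. So $f\in C^{0,\alpha}(\Omega)$, and both (S) and (\ref{phi}) hold.

At the point $(0,s^{1+\gamma})$ we have $s/2\le\sigma\le Cs$. Hence
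$$
\sigma(0,0)=0,\qquad \sigma(0,y)\ge\tfrac12|y|^{\frac\alpha{1+\alpha}},
$$
while the origin is an interior point where $f=1$. By (\ref{map}), $|T-\mathrm{id}|$ is comparable to $\sigma$. Thus neither $\sigma$ nor $T$ has a better exponent at the origin.

On the line $x=1$ a direct computation gives $\sigma\ge(1+s)^2/6$, with equality at $s=0$, and there $s\ge(|y|/2)^\alpha$. So the exponent $\alpha$ for $\sigma$ on $\{\sigma>0\}$ is optimal as well.
}\end{Ex}

\begin{Ex}{\rm (A jump ray.) This elementary example serves only to show that the exceptional rays cannot be omitted from Theorem \ref{T1}. Let $\Omega=[-3,3]^2$. Take $\phi\in C^1(\real)$ positive on $(1,2)$ and zero elsewhere, and put $\chi(s)=\max\{1-|s|,0\}$. For $x\le0$ let $r$ be the distance to the half-line $\{-3\}\times[0,\infty)$, and let $\vartheta$ be the polar angle around $(-3,0)$. Put
$$
f=\frac{\phi'(r)}r\,\chi(y)\quad(y\ge0),\qquad f=\frac{\phi'(r)}r\,\chi(\vartheta)\quad(y\le0),
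$$
and $u=r-3$ on $\{1\le r\le2\}$. Extend $f$ and $u$ oddly in $x$. The half-line is at distance $6$ from its mirror image, so $u$ is $1$-Lipschitz, and we extend it to a $1$-Lipschitz function on $\Omega$.

For $y>0$ we use the segments $[-2,2]\times\{y\}$ with $J=1$. For $y<0$ we use the radial segments $1\le r\le2$ and their mirror images, with $J=r$. In the strip $|x|<1$ we find
$$
\sigma=\chi(y)\int_1^2\frac{\phi(r)}{r^2}\,dr\quad(y>0),\qquad \sigma=0\quad(y<0).
$$
On the $x$-axis the upper trace has one arch and the lower trace has two.
}\end{Ex}

\end{document}
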